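\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}

\begin{document}

\title[Unstable components of moduli of curves with symmetries]
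{Fields of definition and number of the unstable components of moduli spaces of curves with simple symmetry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the genus $g$ of the quotient curve is large with respect to the finite group $G$, the components of the moduli space of curves with a free $G$-action are classified by a class in $H_2(G,\ZZ)$. They are then few, and they are defined over cyclotomic fields.

We show that for each fixed $g\geq 3$ both conclusions fail, already for simple groups. Every number field is the field of definition of a component which is a copy of $\sM_g$. Hence the absolute Galois group acts faithfully on the finite simple quotients of the surface group which are invariant under the mapping class group. Moreover, given any power of $p$, there is a fixed $N$ for which the number of components for $\PSL_N(\FF_p)$ with the same homological invariant exceeds that power, for a positive density of primes $p$.

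Both results come from a middle convolution in higher genus, which turns irreducible representations of the surface group into Zariski dense ones, equivariantly and almost injectively.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the moduli spaces of curves with a symmetry group $G$ in the range where genus stabilization has not yet taken place.

We consider free actions, that is, unramified Galois coverings $C\to C'=C/G$, and throughout $g$ is the genus of the \emph{quotient} curve $C'$. Let $\pi$ be the fundamental group of $C'$ and let $\Ga_g=\Out^+(\pi)$ be the mapping class group. Up to automorphisms of $G$, a covering is determined by the kernel of its monodromy $\mu\colon\pi\to G$, which is an element of the finite set
$$
\mathcal N(G):=\{K\lhd \pi \mid \pi/K\cong G\}.
$$
The $\Ga_g$-orbits in $\mathcal N(G)$ are the unmarked topological types.

The moduli stack $\sM_g$ is defined over $\QQ$, and its algebraic fundamental group $\Pi$ is an extension
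$$
1\to\widehat\Ga_g\to\Pi\to\Gal(\overline\QQ/\QQ)\to 1 .
$$
It acts by outer automorphisms on the profinite completion $\widehat\pi$, hence it acts on $\mathcal N(G)$. The corresponding finite \'etale covering
$$
\sH_g(G)\to\sM_g
$$
is the moduli space, over $\QQ$, of our coverings. Its complex components correspond to the topological types. They are permuted by $\Gal(\overline\QQ/\QQ)$, so that each of them has a field of definition.

The image of the fundamental class of $C'$ under $\mu$ is the homological invariant $\e\in H_2(G,\ZZ)$. Building on work of Livingston \cite{Liv}, Dunfield and Thurston \cite{DT} proved that it is stably complete.

\begin{theo}[Dunfield--Thurston]\label{DT}
For a fixed $G$ and $g\gg0$, the invariant $\e$ induces a bijection from the set of complex components of $\sH_g(G)$ to $H_2(G,\ZZ)/\Aut(G)$.
\end{theo}

Catanese, L\"onne and Perroni extended this to ramified coverings \cite{CLP16}, and in \cite{CLP25} they proved stabilization for the higher homology of framed versions of these spaces (see also Putman \cite{Put}). Since $\Pi$ acts on the fundamental class through the cyclotomic character, the stable components are defined over cyclotomic fields.

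In all these theorems the required genus depends on $G$. For simple groups one might hope for much more, in analogy with Wiegold's conjecture for free groups (see \cite{Lub}, and \cite{Han} for recent evidence). Funar and Lochak \cite{FL} showed however, by means of quantum representations, that $\pi$ has infinitely many simple characteristic quotients; see \cite{DGS} for an effective version. These give components isomorphic to $\sM_g$, in addition to the expected ones.

Their examples depend only on a root of unity and a prime. They leave open whether, for simple groups, the additional components are at least few, and whether they can be told apart by some refinement of $\e$ on which the Galois group still acts cyclotomically. Our main result answers both questions in the negative.

\begin{theo}\label{main}
Let $g\geq3$.
\begin{enumerate}
\item For every number field $k$ there are infinitely many finite simple groups $S$ such that $\sH_g(S)$ has a connected component isomorphic, over $\sM_g$, to $\sM_g\otimes_\QQ k$.
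\item Let $r>2g$ be a prime, let $n\geq3$ be odd and not divisible by $r$, and set $N=(2g-1)r^gn$. There is a constant $C_0>0$ such that, for all $p$ in a set of primes of positive density, $\sH_g(\PSL_N(\FF_p))$ has at least $C_0\,p^{(n-1)/2}$ complex components with the same invariant $\e$.
\end{enumerate}
\end{theo}

By (1), \emph{$\Gal(\overline\QQ/\QQ)$ acts faithfully on the set of $\Ga_g$-invariant normal subgroups of $\pi$ with finite simple quotient}. By (2), no invariant taking a bounded number of values can classify the components, even when the genus and the Lie type are both fixed. Faithful Galois actions on components were known for triangle curves and for surfaces of general type \cite{BCG,GJ}. There the field is encoded in a rigid curve, whereas here the quotient curve is arbitrary and there are no branch points.

Theorem \ref{main} is deduced from a more technical statement, which we now describe.

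Let $r>2g$ be a prime, and let $\kappa$ be an algebraically closed field containing a primitive $r$-th root of unity $\zeta$. To a representation $V_0$ of $\pi$ over $\kappa$, of dimension $n$, we attach its {\bf Heisenberg transform}
$$
\theta_\zeta(V_0)\colon\pi\to\PGL_N(\kappa),\qquad N=(2g-1)r^gn .
$$
It is the monodromy of the spaces $H^1(C'\setminus\{x\},W_\zeta\otimes V_0)$ as the point $x$ moves on $C'$. Here $W_\zeta$ is the Schr\"odinger representation of the Heisenberg group of $H_1(C',\ZZ/r)$.

We call $V_0$ {\bf admissible} if it is irreducible, $r\nmid n$, and for each $y\in\pi$ the subgroup of $\kappa^*$ generated by the eigenvalues of $V_0(y)$ has no element of order $r$.

\begin{theo}\label{transform}
Let $g\geq3$. The Heisenberg transform commutes with the action of $\Ga_g$ on isomorphism classes of representations. Moreover, for admissible $V_0$ and $V_0'$:
\begin{enumerate}
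\item if $\theta_\zeta(V_0)$ is conjugate to $\theta_{\zeta'}(V_0')$, then $\zeta=\zeta'$ and $V_0'\cong V_0\otimes\eta$ for a character $\eta$ with $\eta^r=1$;
\item if $\kappa=\CC$, the image of $\theta_\zeta(V_0)$ is Zariski dense in $\PGL_N(\CC)$.
\end{enumerate}
\end{theo}

Every irreducible complex representation is admissible for all large $r$, since the eigenvalues of each $V_0(y)$ lie in an extension of degree at most $n!$ of one finitely generated field. So, up to a finite ambiguity, every $\Ga_g$-orbit of irreducible representations reappears as an orbit of Zariski dense representations.

The construction combines known ideas. Moving a branch point is the trick of Kodaira and Parshin. In genus zero its linear version is the middle convolution of Katz \cite{Katz,DR}, closely related to the Long--Moody construction \cite{Long}. Heisenberg quotients of surface braid groups and the resulting homology representations appear in \cite{CP} and \cite{BPS}. Simple quotients were obtained from Zariski dense representations in \cite{MR} and \cite{FL}, and from the Burau representation in \cite{CLT}.

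The closest precedent of Theorem \ref{transform} is the work of Landesman, Litt and Sawin \cite{LLS}. They prove big monodromy for Kodaira--Parshin families by Hodge theory, assuming that the genus is large compared to the rank. For us it is essential that the genus is fixed and the rank is arbitrary. Our argument is topological, and it rests on the complex of tethered chains of Hatcher and Vogtmann \cite{HV}, the same complex which yields stabilization in \cite{CLP25}.

This complex is known to be connected only for $g\geq 3$, and we do not treat $g=2$. We also prove nothing here about higher homology groups.

Section two contains the computations with cocycles. In section three we define the transform and prove Theorem \ref{transform}. Sections four and five are devoted to parts (2) and (1) of Theorem \ref{main}, respectively.

\subsection{Notation}
From now on $g\geq3$. We write $[x,y]=xyx^{-1}y^{-1}$ and $x^y=y^{-1}xy$. Representations are finite dimensional, and we often denote a group element and the operator by which it acts by the same letter. For an automorphism $s$ and a representation $V$ we set $sV:=V\circ s^{-1}$.

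A cocycle is a map $z$ with $z(xy)=z(x)+xz(y)$. The coboundary of a vector $v$ is $(\partial v)(x)=(1-x)v$. Every cocycle satisfies
\begin{equation}\label{conj}
z(uxu^{-1})=(1-uxu^{-1})z(u)+u\,z(x).
\end{equation}

\section{Tethered chains and cocycles}

Let $\Sigma_{g,1}$ be a compact oriented surface of genus $g$ with one boundary component. Its fundamental group $F$, based on the boundary, is free. If $c\in F$ is the boundary loop, then $\pi=F/\langle\langle c\rangle\rangle$. A \emph{geometric basis} is a free basis $(a_1,b_1,\dots,a_g,b_g)$ of $F$ with
$$
\ga_1\cdots\ga_g=c,\qquad \ga_i:=[a_i,b_i].
$$
The mapping class group $\Ga_{g,1}$ is the group of automorphisms of $F$ which fix $c$. It maps onto $\Aut^+(\pi)$, with kernel generated by the conjugation by $c$. It is finitely generated and, since $g\geq3$, perfect (see \cite{FM}).

\subsection{Handle loops}

\begin{defin}
A \emph{handle loop} is the first commutator $\ga_1$ of some geometric basis. Two handle loops are \emph{adjacent} if they are, in some order, the commutators $\ga_1,\ga_2$ of one geometric basis.
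\end{defin}

A handle loop $\ga=\ga_1$ cuts the surface in two pieces. Their fundamental groups $A_\ga=\langle a_1,b_1\rangle$ and $B_\ga=\langle a_2,\dots,b_g\rangle$ depend only on $\ga$.

\begin{lemma}\label{loops}
\begin{enumerate}
\item For every geometric basis, $\ga_1,\ga_2,\ga_3$ are pairwise adjacent handle loops, and $a_2^{-1}\ga_1a_2$ is a handle loop.
\item The entries $a_2$ of all the geometric bases generate $F$.
\item Any two handle loops are joined by a sequence of adjacent ones.
\end{enumerate}
\end{lemma}

\begin{proof}
Two consecutive pairs of a geometric basis can be exchanged, keeping either one unchanged and conjugating the other. For instance
\begin{equation}\label{swap}
(a_2,\,b_2,\,a_1^{\ga_2},\,b_1^{\ga_2},\,a_3,\dots,b_g)
\end{equation}
is a geometric basis. This gives the first claim in (1). It also shows that any pair $(a_i,b_i)$ can be moved unchanged to the second place. Since $[ab,b]=[a,b]$, the same holds for $(a_ib_i,b_i)$, and (2) follows.

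Set $u=\ga_1a_2$ and consider
$$
(a_1^u,\,b_1^u,\,a_2^u,\,b_2u,\,a_3,\dots,b_g).
$$
This is a free basis, because its first four entries are obtained by replacing $b_2$ with $ub_2$ and then conjugating by $u$. It is geometric, because
$$
\ga_1^u\,[a_2^u,b_2u]=u^{-1}\ga_1a_2\,u\,b_2a_2^{-1}b_2^{-1}=u\,b_2a_2^{-1}b_2^{-1}=\ga_1\ga_2 .
$$
Its first commutator is $\ga_1^u=a_2^{-1}\ga_1a_2$.

For (3), recall that a tethered chain consists of two simple closed curves meeting transversely once, together with an arc joining them to a fixed interval of the boundary. Disjoint systems of tethered chains form a simplicial complex, which is $\frac12(g-3)$-connected \cite{HV}, hence connected. The boundary of a regular neighbourhood of a tethered chain defines an element of $F$, equivariantly for $\Ga_{g,1}$. The first two standard chains span an edge and give $\ga_1$ and $\ga_2$. As $\Ga_{g,1}$ is transitive on the vertices and on the edges, the vertices give exactly the handle loops, and each edge gives an adjacent pair.
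\end{proof}

\subsection{The three blocks}

\begin{defin}
Let $t\in\kappa^*$, $t\neq1$. A representation $V$ of $F$ is \emph{$t$-regular} if $c$ acts as the scalar $t$, and no handle loop has the eigenvalue $1$ or $t$. We then set
$$
M(V):=\{z\in Z^1(F,V)\mid z(c)=0\}.
$$
\end{defin}

Since $t\neq1$, each class in $H^1(F,V)$ has exactly one representative in $M(V)$. Hence $\dim M(V)=(2g-1)d$, where $d=\dim V$.

Let $\phi\in\Ga_{g,1}$ and $J\in\GL(V)$ satisfy $JV(x)=V(\phi(x))J$ for all $x$. The pair $(\phi,J)$ acts on $M(V)$ by
$$
z\mapsto J\circ z\circ\phi^{-1}.
$$
The boundary circle has no cohomology with coefficients in $V$. So Poincar\'e duality identifies $M(V^*)$ with the dual of $M(V)$, and $(\phi,{}^tJ^{-1})$ acts as the inverse transpose of $(\phi,J)$. Note that $V^*$ is $t^{-1}$-regular.

Fix a handle loop $\ga$ and set $\delta=\ga^{-1}c\in B_\ga$. A cocycle on $F=A_\ga*B_\ga$ is a pair of cocycles on the two factors. We define three subspaces of $M(V)$:
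\begin{itemize}
\item $Z'_\ga$ consists of the cocycles vanishing on $\ga$ and on $B_\ga$;
\item $Z''_\ga$ consists of the cocycles vanishing on $\delta$ and on $A_\ga$;
\item $E_\ga$ consists of the cocycles $e_\ga(v)$, for $v\in V$, given by
$$
e_\ga(v)|_{A_\ga}=\partial\big((1-\ga)^{-1}v\big),\qquad
e_\ga(v)|_{B_\ga}=\partial\big((t-\ga)^{-1}v\big).
$$
\end{itemize}
We have $e_\ga(v)(\ga)=v$, and $e_\ga(v)(c)=0$ because $\ga(1-\delta)=\ga-t$.

Let $\phi_\ga\in\Ga_{g,1}$ be given by $x\mapsto\ga x\ga^{-1}$ on $A_\ga$ and by $x\mapsto\delta^{-1}x\delta$ on $B_\ga$. On $\pi$ it induces the conjugation by $\ga$. Since $V(\delta)^{-1}=t^{-1}V(\ga)$, the pair $(\phi_\ga,V(\ga))$ acts on $M(V)$. We call this operator $\tau_\ga$.

\begin{lemma}\label{blocks}
We have $M(V)=Z'_\ga\oplus E_\ga\oplus Z''_\ga$, with summands of dimensions $d$, $d$ and $(2g-3)d$. The projection onto $E_\ga$ is
$$
P_\ga z:=e_\ga(z(\ga)).
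$$
Identifying $E_\ga$ with $V$ by $e_\ga$, we have $\tau_\ga=1\oplus V(\ga)\oplus t$. In particular $P_\ga$ is the spectral projector of $\tau_\ga$ for the eigenvalues different from $1$ and $t$.
\end{lemma}

\begin{proof}
The elements of $M(V)$ vanishing on $\ga$ vanish also on $\delta$, so they form the space $Z'_\ga\oplus Z''_\ga$. This gives the decomposition. The dimensions follow because $1-\ga$ and $1-\delta$ are invertible, so that evaluation at $\ga$ on $Z^1(A_\ga,V)$, and at $\delta$ on $Z^1(B_\ga,V)$, is onto.

We now use \eqref{conj}. For $z\in Z'_\ga$ and $x\in A_\ga$ we get $\ga z(\ga^{-1}x\ga)=z(x)$. For $z\in Z''_\ga$ and $x\in B_\ga$ we get $\ga z(\delta x\delta^{-1})=\ga\delta z(x)=tz(x)$. Finally, on each of the two factors $\tau_\ga$ sends $\partial w$ to $\partial(\ga w)$, hence $\tau_\ga e_\ga(v)=e_\ga(\ga v)$.
\end{proof}

\begin{lemma}\label{adjacent}
Let $\ga,\ga'$ be adjacent. The restriction of $e_\ga(v)$ to $A_{\ga'}$ is the coboundary of $t^j(t-\ga)^{-1}v$, where $j\in\{0,1\}$ does not depend on $v$. In particular $P_{\ga'}$ is injective on $E_\ga$. Moreover $E_\ga\cap E_{\ga'}=0$.
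\end{lemma}

\begin{proof}
If $(\ga,\ga')=(\ga_1,\ga_2)$ the first claim holds with $j=0$, since $A_{\ga_2}\subset B_{\ga_1}$.

Let $(\ga,\ga')=(\ga_2,\ga_1)$ and $w=(t-\ga)^{-1}v$. By \eqref{swap}, each $y\in A_{\ga'}$ has the form $\ga x\ga^{-1}$ with $x\in B_\ga$. Then \eqref{conj} gives
$$
e_\ga(v)(y)=(1-y)(v+\ga w)=(1-y)\,tw .
$$
In both cases $v\mapsto e_\ga(v)(\ga')$ is injective, since $1-\ga'$ is invertible.

Suppose that $e_{\ga_1}(v_1)=e_{\ga_2}(v_2)$. Evaluating at $\ga_3\in B_{\ga_1}\cap B_{\ga_2}$ we find that $w:=(t-\ga_1)^{-1}v_1$ equals $(t-\ga_2)^{-1}v_2$. Evaluating at $\ga_2$ we find $(1-\ga_2)w=v_2=(t-\ga_2)w$. Hence $w=0$.
\end{proof}

\subsection{Invariant subspaces}

\begin{prop}\label{invariant}
Let $V$ be $t$-regular, and let $L\subset M(V)$ be a subspace stable under all the projectors $P_\ga$. Then
$$
U_\ga:=\{z(\ga)\mid z\in L\}
$$
is a subrepresentation $U$ of $V$ which does not depend on the handle loop $\ga$. If $U=0$, then $L=0$.
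\end{prop}

\begin{proof}
By assumption $e_\ga(U_\ga)=P_\ga L\subset L$. Set
$$
U'_\ga=(1-\ga)^{-1}U_\ga,\qquad U''_\ga=(t-\ga)^{-1}U_\ga .
$$
For adjacent $\ga,\ga'$, Lemma \ref{adjacent} gives $U''_\ga\subset U'_{\ga'}$ and $U''_{\ga'}\subset U'_\ga$. Comparing dimensions, both inclusions are equalities. Therefore, for any geometric basis,
$$
U'_{\ga_1}=U''_{\ga_2}=U'_{\ga_3}=U''_{\ga_1}.
$$
So $U_\ga$ is stable under $(1-\ga)(t-\ga)^{-1}=1+(1-t)(t-\ga)^{-1}$, and hence under $\ga$. It follows that $U_\ga=U'_\ga=U''_\ga$. By Lemma \ref{loops}(3) this subspace is the same, say $U$, for all handle loops.

Take a geometric basis, and set $\ga=\ga_1$ and $u=a_2^{-1}$. By Lemma \ref{loops}(1), $\tilde\ga=u\ga u^{-1}$ is a handle loop. For $v\in U$ put $w'=(1-\ga)^{-1}v$ and $w''=(t-\ga)^{-1}v$. By \eqref{conj},
$$
e_\ga(v)(\tilde\ga)=(1-\tilde\ga)(1-u)w''+u(1-\ga)w'=(1-\tilde\ga)\big(w''+u(w'-w'')\big).
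$$
This vector lies in $U$, which is stable under $\tilde\ga$ and contains $w''$. Hence $u(w'-w'')\in U$. But
$$
w'-w''=(t-1)(1-\ga)^{-1}(t-\ga)^{-1}v
$$
runs through all of $U$. So $U$ is stable under $a_2$, and by Lemma \ref{loops}(2) under $F$.

If $U=0$ and $z\in L$, then $z(\ga)=z(\tilde\ga)=0$, and \eqref{conj} gives $z(u)=0$. Thus $z$ vanishes on a set of generators of $F$.
\end{proof}

\begin{cor}\label{irreducible}
Let $V$ and $V'$ be $t$-regular.
\begin{enumerate}
\item If $V$ is irreducible, the projectors $P_\ga$ act irreducibly on $M(V)$.
\item If there is an isomorphism $T\colon M(V)\to M(V')$ commuting with all the $P_\ga$, then $V\cong V'$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) For a stable subspace $L\neq0$ we have $U=V$, so $L$ contains all the $E_\ga$. By Lemma \ref{blocks} the transpose of $P_\ga$ is the corresponding projector of $M(V^*)$. These projectors therefore kill the annihilator of $L$, which is then zero by Proposition \ref{invariant}.

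(2) Apply Proposition \ref{invariant} to the graph $L\subset M(V\oplus V')$ of $T$. The space $P_\ga L$ is the graph of an isomorphism between the two spaces $E_\ga$. Hence the subrepresentation $U\subset V\oplus V'$ is the graph of an isomorphism $V\to V'$.
\end{proof}

\section{The Heisenberg transform}

\subsection{The definition}\label{definition}
Let $r>2g$ be a prime, so that $r\geq7$, and let $\langle\,,\rangle$ be the intersection form. By the theorem of Stone and von Neumann there is, up to isomorphism, a unique irreducible representation $W_\zeta$ of $F$ over $\kappa$ such that
$$
W_\zeta([x,y])=\zeta^{\langle x,y\rangle},\qquad W_\zeta(x)^r=1\qquad\text{for all }x,y\in F .
$$
It has dimension $r^g$ and is given by matrices with entries in $\ZZ[\zeta]$. By uniqueness, $\phi W_\zeta\cong W_\zeta$ for every $\phi\in\Ga_{g,1}$.

Let $V_0$ be a representation of $\pi$ and set $V=W_\zeta\otimes V_0$. On $V$ the loop $c$ acts as $t=\zeta^g\neq1$, and a handle loop $\ga$ acts as $\zeta\otimes V_0(\ga)$. The definition of $M(V)$ and of the action of the pairs $(\phi,J)$ uses only that $c$ acts as $t\neq 1$.

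\begin{defin}
For $y\in\pi$ choose $\phi\in\Ga_{g,1}$ inducing $x\mapsto yxy^{-1}$ on $\pi$, and choose an invertible $J_W$ with $J_WW_\zeta(x)=W_\zeta(\phi(x))J_W$. Then
$$
\theta_\zeta(V_0)(y)\in\PGL(M(V))
$$
is the class of the operator defined by the pair $(\phi,J_W\otimes V_0(y))$.
\end{defin}

The operator $J_W$ is unique up to a scalar, and the conjugation by $c$ acts on $M(V)$ as a scalar. So $\theta_\zeta(V_0)$ is a well defined homomorphism. By transport of structure, the transform commutes with the action of $\Ga_g$ and with the automorphisms of $\kappa$, the latter acting also on $\zeta$. By Poincar\'e duality, the dual of $\theta_\zeta(V_0)$ is $\theta_{\zeta^{-1}}(V_0^*)$.

Let $\pi_r$ be the kernel of $\pi\to H_1(\pi,\ZZ/r)$, and let $F_r$ be its inverse image in $F$. The group $F_r$ acts on $W_\zeta$ by scalars.

\begin{lemma}\label{admissible}
If $V_0$ is admissible, then $V_0|_{\pi_r}$ is irreducible, and $V$ is irreducible and $t$-regular. For each handle loop $\ga$, the element $\theta_\zeta(V_0)(\ga)$ is the class of $\tau_\ga$.
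\end{lemma}

\begin{proof}
By Clifford theory $V_0|_{\pi_r}$ is a sum of irreducible representations of equal dimension, whose number is a power of $r$. As $r\nmid n$, it is irreducible. Hence the algebra spanned by $V(F)$ contains $1\otimes\End(V_0)$, and then also $\End(W_\zeta)\otimes1$.

An eigenvalue $1$ or $t$ of $V(\ga)$ would give an eigenvalue $\zeta^{-1}$ or $\zeta^{g-1}$ of $V_0(\ga)$, and both have order $r$. For the last claim take $\phi=\phi_\ga$ and $J_W=\zeta$.
\end{proof}

\subsection{Proof of Theorem \ref{transform}(1)}
Let $V'=W_{\zeta'}\otimes V_0'$ and $t'=\zeta'^{\,g}$. Let $T\colon M(V)\to M(V')$ conjugate the two transforms, so that $\dim V=\dim V'=d$.

For each handle loop, $T\tau_\ga T^{-1}$ is a scalar multiple of $\tau'_\ga$. The eigenvalue $t$ of $\tau_\ga$ has multiplicity $(2g-3)d>N/2$, and so does the eigenvalue $t'$ of $\tau'_\ga$. Therefore $T$ conjugates
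$$
t^{-1}\tau_\ga=t^{-1}\oplus\big(\zeta^{1-g}\otimes V_0(\ga)\big)\oplus1
$$
to the analogous operator for $V'$.

Suppose that $t\neq t'$. Then $t^{-1}$ is an eigenvalue of the middle block for $V'$, so that $\zeta^{-g}\zeta'^{\,g-1}$ is an eigenvalue of $V_0'(\ga)$. By admissibility $\zeta^{-g}\zeta'^{\,g-1}=1$, and symmetrically $\zeta'^{\,-g}\zeta^{g-1}=1$. These equations give $\zeta'=\zeta^{-1}$ and $\zeta^{2g-1}=1$, which contradicts $r>2g$.

Hence $t=t'$ and $\zeta=\zeta'$. Then $T$ commutes with the $\tau_\ga$, and so with the $P_\ga$. By Corollary \ref{irreducible}(2) we have $V\cong V'$. Restricting to $F_r$, we see that the irreducible representations $V_0|_{\pi_r}$ and $V_0'|_{\pi_r}$ are isomorphic. So $V_0$ and $V_0'$ differ by a character of $\pi/\pi_r$. \qed

\subsection{Proof of Theorem \ref{transform}(2)}
We use the following part of the classification of the representations admitting a cocharacter with two weights (\cite{Serre}; the multiplicities are listed in \cite[Table 4.2]{Pink}).

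\begin{theo}\label{twoweights}
Let $M$ be an irreducible representation of a simple complex Lie algebra $\mathfrak s$. Suppose that some $X\in\mathfrak s$ acts semisimply with exactly two eigenvalues, of different multiplicities. Then $\mathfrak s=\mathfrak{sl}(Y)$ and $M=\Lambda^jY$ for a vector space $Y$, with $1\leq j\leq\frac12\dim Y$. If $j\geq2$, the smaller eigenspace of every such $X$ has the form $v\wedge\Lambda^{j-1}Y$.
\end{theo}

Let $M=M(V)$. Let $\mathbf G\subset\GL(M)$ be the inverse image of the Zariski closure of the image of $\theta_\zeta(V_0)$, and let $\mathfrak g$ be its Lie algebra.

\smallskip
\emph{Step 1. The Lie algebra $\mathfrak h$ generated by the scalars and the $P_\ga$ is $\mathfrak{gl}(M)$.}

By Corollary \ref{irreducible}(1), $\mathfrak h$ acts irreducibly. So $\mathfrak h=\CC\oplus\mathfrak s_1\oplus\dots\oplus\mathfrak s_m$ with $\mathfrak s_i$ simple, and $M$ is a tensor product of irreducible representations of the $\mathfrak s_i$. A semisimple element with nonzero components in two of the $\mathfrak s_i$ has at least three eigenvalues. Hence each $P_\ga$ lies in some $\CC\oplus\mathfrak s_i$.

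By Lemma \ref{adjacent} the projectors of adjacent handle loops do not commute, so they have the same index $i$. By Lemma \ref{loops}(3) we get $m=1$.

The rank of $P_\ga$ is $N/(2g-1)<N/2$, so Theorem \ref{twoweights} applies. For $j\geq2$ any two subspaces $v\wedge\Lambda^{j-1}Y$ have nonzero intersection, while $E_{\ga_1}\cap E_{\ga_2}=0$. Hence $j=1$.

\smallskip
\emph{Step 2. The group $\mathbf G$ contains $\sigma_\ga:=1\oplus\zeta\oplus\zeta^g$.}

Write $\tau_\ga=\sigma_\ga\rho$, where $\rho=1\oplus(1\otimes V_0(\ga))\oplus1$ commutes with $\sigma_\ga$. The character group of the Zariski closure of $\langle\rho\rangle$ is the group generated by the eigenvalues of $\rho$. It has no element of order $r$, so $\rho$ lies in the closure of the group generated by $\rho^r=\tau_\ga^r$. Thus $\rho$ and $\sigma_\ga$ belong to $\mathbf G$.

\smallskip
\emph{Step 3. Either $\mathfrak g=\CC$ or $\mathfrak g=\mathfrak{gl}(M)$.}

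The integers $0,\pm1,\pm(g-1),\pm g$ are distinct modulo $r$. So the eigenspaces of $\mathrm{Ad}(\sigma_\ga)$ on $\mathfrak{gl}(M)$ are the six off-diagonal blocks and the block diagonal part. On each of them $\mathrm{ad}(P_\ga)$ is a scalar. By Step 2, $\mathfrak g$ is therefore normalized by all the $P_\ga$, and by Step 1 it is an ideal of $\mathfrak{gl}(M)$.

\smallskip
\emph{Step 4. The group $\mathbf G/\CC^*$ is infinite.}

Let $\ga,\ga'$ be adjacent, and let $z\in E_\ga$ be an eigenvector of $P_\ga P_{\ga'}$. By Lemma \ref{adjacent}, $z$ and $P_{\ga'}z$ span a plane $Q$. This plane is stable under $P_\ga$ and $P_{\ga'}$, and both have rank one on it.

By the same lemma the elements of $Q$ restrict to coboundaries on $A_\ga$ and on $A_{\ga'}$, so they have no component in $Z'_\ga$ or $Z'_{\ga'}$. Hence on $Q$ we have
$$
\zeta^{-g}\sigma_\ga=1+(\zeta^{1-g}-1)P_\ga ,
$$
and similarly for $\ga'$. We obtain two elements of order $r\geq7$ of $\PGL(Q)$.

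In a finite subgroup of $\PGL_2(\CC)$ two such elements lie in a common cyclic subgroup, so they have the same eigenlines. But $z$ is an eigenvector of $P_\ga$ and not of $P_{\ga'}$.

\smallskip
Steps 3 and 4 show that $\mathfrak g=\mathfrak{gl}(M)$. \qed

\subsection{Reduction modulo $p$}
We need strong approximation in the following form (\cite[Theorem 1.1]{Wei}, \cite[Theorem 0.5]{LP}).

\begin{theo}[Weisfeiler, Larsen--Pink]\label{SA}
Let $R\subset\CC$ be a finitely generated ring, and let $\Delta\subset\GL_N(R)/R^*$ be a finitely generated group which is Zariski dense in $\PGL_N(\CC)$. There is a nonzero $f\in R$ with the following property. For every homomorphism $R[1/f]\to\overline\FF_p$, the commutator subgroup of the image of $\Delta$ in $\PGL_N(\overline\FF_p)$ is conjugate to a simple group $\PSL_N(q)$ or $\PSU_N(q)$, with $q$ a power of $p$. It equals $\PSL_N(\FF_p)$ if the homomorphism has values in $\FF_p$.
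\end{theo}

A complex representation $V_0$ is defined over a finitely generated ring $R$ containing $\zeta$. After inverting a nonzero element of $R$, the module $M(V)$ is free and the operators $J_W$ for the generators of $\pi$ are invertible over $R$. Then each reduction of the transform is the transform of the reduction.

Over $\overline\FF_p$ all images are finite, and the image of an admissible representation has order prime to $r$. So in Theorem \ref{transform}(1) we must have $\eta=1$. We write $V_0^{(j)}$ for the twist of $V_0$ by the $j$-th power of Frobenius.

\begin{prop}\label{kernels}
Let $V_0,V_0'$ be admissible over $\overline\FF_p$. Suppose that the images of $\theta_\zeta(V_0)$ and $\theta_{\zeta'}(V_0')$ are conjugate to the same group $S=\PSL_N(q)$ or $\PSU_N(q)$. Then the two transforms have the same kernel if and only if, for some $j$,
$$
(\zeta',V_0')\cong(\zeta^{p^j},V_0^{(j)})\qquad\text{or}\qquad(\zeta',V_0')\cong(\zeta^{-p^j},V_0^{(j)*}).
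$$
\end{prop}

\begin{proof}
If the kernels agree, the transforms differ by an automorphism of $S$. By \cite{Ste}, this is composed of a conjugation in $\PGL_N(\overline\FF_p)$, a power of Frobenius, and possibly the inverse transpose. The transform commutes with Frobenius and with duality, so Theorem \ref{transform}(1) applies. Conversely, these operations do not change the kernel.
\end{proof}

\section{Main theorem: the number of components}

In this section we prove Theorem \ref{main}(2). Write $n=2l+1$.

Let $K$ be the kernel of the homomorphism $\pi\to\ZZ/n$ which sends $a_1$ to $1$ and the other generators to $0$. Let $\sigma$ generate the deck group of the corresponding covering. The handle $(a_2,b_2)$ lifts to $n$ disjoint handles, with classes $\alpha_i=\sigma^i\alpha_0$ and $\beta_i=\sigma^i\beta_0$ in $H_1(K,\ZZ)$, for $i\in\ZZ/n$. They form a symplectic basis of an orthogonal direct summand.

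For $x,y_1,\dots,y_l\in\kappa^*$ let $\chi$ be the character of $K$ with
$$
\chi(\alpha_0)=x,\qquad\chi(\beta_i)=y_i\quad(1\leq i\leq l),
$$
which is trivial on the remaining $\alpha_i,\beta_i$ and on the orthogonal complement. Set $V_0(x,y)=\Ind_K^\pi\chi$. If $x\neq1$ the characters $\sigma^i\chi$ are distinct, so $V_0(x,y)$ is irreducible of dimension $n$.

\smallskip
\emph{Step 1. Construction of surjections.}

First let $x,y_i\in\CC$ be algebraically independent. The $n$-th power of any eigenvalue of $V_0(x,y)$ is a monomial in these numbers. So a root of unity in the group generated by the eigenvalues has order dividing $n$, and $V_0(x,y)$ is admissible. By Theorem \ref{transform}(2) we can apply Theorem \ref{SA}. Clearing denominators, we obtain a nonzero polynomial $f(x,y)$ with coefficients in $\ZZ[\zeta]$, outside of whose zeros the conclusion of that theorem holds.

The operators representing the generators of $\pi$ are automorphisms of a projective module over $\QQ(\zeta)[x^{\pm1},y_i^{\pm1}]$. Their determinants are therefore constant multiples of monomials. Let $E$ be a Galois number field containing $\zeta$ and the $N$-th roots of these constants. Choose $e$ such that $E$ contains no primitive $r^e$-th root of unity. By Chebotarev's theorem, the primes $p$ which split completely in $E$ and satisfy $p\not\equiv1\pmod{r^e}$ have positive density.

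For such a prime, fix a prime of $E$ above it. Let $\Lambda\subset\FF_p^*$ be the group of the $N$-th powers of order prime to $r$. Its order $m$ satisfies $m\geq(p-1)/(Nr^e)$.

For large $p$, only a bounded number of values $x\in\FF_p$ make $f(x,\cdot)$ the zero polynomial. We fix a generator $x$ of $\Lambda$ which is not one of them. Then $f(x,y)\neq0$ for all but $O(m^{l-1})$ of the points $y\in\Lambda^l$. For these points $V_0(x,y)$ is admissible. The image of its transform lies in $\PSL_N(\FF_p)$, because the determinants are $N$-th powers, and by Theorem \ref{SA} it is equal to $\PSL_N(\FF_p)$.

\smallskip
\emph{Step 2. Separation of the orbits.}

Suppose that two of these surjections have kernels in the same $\Ga_g$-orbit. All the data are defined over $\FF_p$ and $\zeta\neq\zeta^{-1}$. So Proposition \ref{kernels} shows that the two representations $V_0(x,y)$ lie in the same $\Ga_g$-orbit.

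Let $\Ga'\subset\Aut^+(\pi)$ be the stabilizer of the homomorphism $\pi\to\ZZ/n$. Its index is at most $n^{2g}$. It acts on $H^1(K,\Lambda)$ commuting with $\sigma$ and preserving the cup product. Identify $\Lambda$ with $\ZZ/m$ by the logarithm to the base $x$, and set
$$
I_j(\chi):=\chi\cup\sigma^j\chi\in\ZZ/m\qquad(1\leq j\leq l).
$$
These numbers are invariant under $\Ga'$ and under $\sigma$. Hence they depend only on the $\Ga'$-orbit of the isomorphism class of $\Ind_K^\pi\chi$.

In the dual basis we have $\chi=\alpha_0^*+\sum_i(\log y_i)\beta_i^*$. Since $i+j\not\equiv0\pmod n$ for $1\leq i,j\leq l$, we find $I_j(\chi)=-\log y_j$. So different points $y$ give different $\Ga'$-orbits.

We have found at least $(m^l-O(m^{l-1}))/n^{2g}$ components. The group $H_2(\PSL_N(\FF_p),\ZZ)$ has order $\gcd(N,p-1)\leq N$ (see \cite{Ste}), so at least a fraction $1/N$ of them have the same invariant $\e$. As $m$ is bounded below by a constant multiple of $p$, this proves Theorem \ref{main}(2). \qed

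\section{The Main Theorem: fields of definition}

In this section we prove Theorem \ref{main}(1). We apply the transform twice: first to obtain a simple quotient with a small stabilizer, and then to merge an orbit of such quotients into a single one.

The arithmetic input is the following result \cite[Theorem C and Section 6]{HM}.

\begin{theo}[Hoshi--Mochizuki]\label{HM}
The kernel of $\Pi\to\Out(\widehat\pi)$ is contained in $\widehat\Ga_g$.
\end{theo}

\subsection{Galois equivariance}
Representations of $\pi$ and of $F$ over $\overline\FF_p$ have finite image, so they extend to the profinite completions.

\begin{lemma}\label{equivariant}
Let $V_0$ be admissible over $\overline\FF_p$ and let $s\in\Pi$. Then $s\,\theta_\zeta(V_0)$ is conjugate to $\theta_{\zeta'}(sV_0)$, for some primitive $r$-th root of unity $\zeta'$.
\end{lemma}

\begin{proof}
Let $\Pi_1$ be the algebraic fundamental group of the universal curve over $\sM_g$, an extension of $\Pi$ by $\widehat\pi$. The universal once-punctured curve gives a homomorphism $\Pi_1\to\Out(\widehat F)$. It extends the outer action of $\Aut^+(\pi)$ on $F$, and on the quotient $\widehat\pi$ of $\widehat F$ it induces the outer action of $\Pi$.

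For an irreducible representation $V$ of $\widehat F$, the stabilizer of its isomorphism class in $\Pi_1$ acts projectively on $H^1(\widehat F,V)=H^1(F,V)$. For $V=W_\zeta\otimes V_0$ the restriction of this action to $\pi$ is $\theta_\zeta(V_0)$, by Schur's lemma.

Lift $s$ to $\Pi_1$. By transport of structure, $s\,\theta_\zeta(V_0)$ is the projective action of $\widehat\pi$ on $H^1(\widehat F,sV)$, where $sV=sW_\zeta\otimes sV_0$. The element $s$ multiplies the intersection form modulo $r$ by a unit. So $sW_\zeta\cong W_{\zeta'}$ for some $\zeta'$, by the characterization of $W_\zeta$ in Subsection \ref{definition}.
\end{proof}

From now on we fix $k\subset\overline\QQ$, and we let $\Pi_k\subset\Pi$ be the inverse image of $\Gal(\overline\QQ/k)$. This is the fundamental group of $\sM_g\otimes k$. We have to find normal subgroups of $\widehat\pi$ with finite simple quotient whose stabilizer in $\Pi$ is exactly $\Pi_k$.

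\subsection{A simple quotient with small stabilizer}

\begin{prop}\label{small}
There is an open normal subgroup $K_1\subset\widehat\pi$, with quotient $S_1=\PSL_{N_1}(\FF_{p_1})$, whose stabilizer in $\Pi$ is contained in $\Pi_k$.
\end{prop}

\begin{proof}
The group $\Out(\widehat\pi)$ is the inverse limit of the groups $\Out(\widehat\pi/K)$, for $K$ open and characteristic. By Theorem \ref{HM} and compactness there is such a $K$ with the following property: every $s\in\Pi$ which acts on $G:=\widehat\pi/K$ by an inner automorphism lies in $\Pi_k$.

Choose distinct primes $\ell_h\equiv1\pmod{|G|}$, one for each $h\in G$. By an Euler characteristic count, the semisimple $G$-module $\Hom(K,\FF_{\ell_h})$ is the sum of $2g-2$ regular representations and two trivial ones. Let $\omega_h\in\FF_{\ell_h}^*$ have the same order as $h$. In one copy of $\FF_{\ell_h}[G]$ take
$$
\chi_h=\sum_{i\bmod\mathrm{ord}(h)}\omega_h^{-i}h^i .
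$$
Then
\begin{equation}\label{rigid}
h\ \text{is the only element of $G$ which multiplies $\chi_h$ by $\omega_h$.}
\end{equation}
Indeed, such an element preserves the support of $\chi_h$, so it is a power $h^i$, and $h^i$ multiplies $\chi_h$ by $\omega_h^i$.

Let $\chi\colon K\to\CC^*$ be the character of order $\prod_h\ell_h$ whose primary components are the $\chi_h$, and set $V_0=\Ind_K^{\widehat\pi}\chi$. By \eqref{rigid} for $h=1$, the stabilizer of $\chi$ in $G$ is trivial, so $V_0$ is irreducible. It is admissible for any prime $r>2g$ which does not divide the order of its image.

The transform $\theta_\zeta(V_0)$ is Zariski dense. Over a suitable number field it is represented by matrices of determinant $1$. We reduce it modulo a large prime $p_1$ which splits completely in this field. The reduction of $V_0$ is still admissible, and by Theorem \ref{SA} the image of its transform is $\PSL_{N_1}(\FF_{p_1})$. Let $K_1$ be the kernel.

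Suppose that $sK_1=K_1$. By Lemma \ref{equivariant} and Proposition \ref{kernels}, $\Ind(s\chi)\cong\Ind(\chi^j)$ for some $j$ prime to the order of $\chi$. Changing the representative of $s$ in $\Aut(\widehat\pi)$ by an inner automorphism, we may assume that $s\chi=\chi^j$. In additive notation, $s\chi_h=j\chi_h$ for all $h$.

Applying $s$ to the equation $h\chi_h=\omega_h\chi_h$ we obtain $s(h)\chi_h=\omega_h\chi_h$. By \eqref{rigid}, $s(h)=h$ for all $h\in G$. Hence $s\in\Pi_k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}
Let $X$ be the orbit of $K_1$ under $\Pi_k$, a finite set. If $sX=X$, then $sK_1=uK_1$ with $u\in\Pi_k$, and $u^{-1}s\in\Pi_k$ by Proposition \ref{small}. So the stabilizer of $X$ in $\Pi$ is exactly $\Pi_k$.

The members of $X$ are distinct normal subgroups with nonabelian simple quotient. Hence the map
$$
\widehat\pi\to\prod_{K\in X}\widehat\pi/K\cong S_1^{X}
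$$
is onto. The Steinberg representation of $S_1$ is faithful, absolutely irreducible, defined over $\QQ$ and invariant under $\Aut(S_1)$. Let $V_0$ be the tensor product of the Steinberg representations of the factors. It is an irreducible representation of $\widehat\pi$, defined over $\QQ$ and therefore self-dual.

Its isomorphism class depends only on $X$. Conversely it determines $X$, which is the set of maximal normal subgroups containing its kernel. Thus
\begin{equation}\label{stab}
sV_0\cong V_0\iff s\in\Pi_k .
\end{equation}
The same holds for the reduction of $V_0$ modulo any prime which does not divide $|S_1|$.

Choose a prime $r>2g$ which does not divide $|S_1|$. Then $V_0$ is admissible, and $\theta=\theta_\zeta(V_0)$ is Zariski dense. Since $\Pi_k\supset\widehat\Ga_g$, the irreducible representation $W_\zeta\otimes V_0$ is invariant under all of $\Ga_{g,1}$. So the pairs $(\phi,J)$ extend $\theta$ to a homomorphism
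$$
\Aut^+(\pi)\to\PGL_N(\QQ(\zeta)).
$$

The group $\Aut^+(\pi)$ is finitely generated and perfect. By Theorem \ref{SA}, for all large $p$ its image modulo a prime above $p$ is a simple group $S=\PSL_N(q)$ or $\PSU_N(q)$. The image of $\pi$ is normal in $S$, and it is nontrivial for large $p$. Hence it is $S$. Let $K_2\subset\widehat\pi$ be the kernel.

Finally we take $p$ to be a primitive root modulo $r$, which is possible for infinitely many $p$. The reduction of $V_0$ is isomorphic to its dual and to all its Frobenius twists, while every $\zeta'$ has the form $\zeta^{p^j}$. So Lemma \ref{equivariant} and Proposition \ref{kernels} give
$$
sK_2=K_2\iff sV_0\cong V_0 .
$$
By \eqref{stab}, the stabilizer of $K_2\in\mathcal N(S)$ is $\Pi_k$. Therefore the connected component of $\sH_g(S)$ which corresponds to the orbit of $K_2$ is $\sM_g\otimes_\QQ k$. Different primes $p$ give different groups $S$, and the proof of Theorem \ref{main} is complete. \qed

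\begin{rem}
For $k=\QQ$ the subgroup $K_2$ is also fixed by complex conjugation, which acts as an orientation reversing mapping class. So $K_2\cap\pi$ is characteristic in $\pi$. For $g\geq3$ this recovers the theorem of Funar and Lochak \cite{FL} without quantum representations.
\end{rem}

\end{document}
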